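\documentclass{amsart}

\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\Ab}{\mathbb{A}}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\Ga}{\mathbb{G}_a}
\newcommand{\Qb}{\mathbb{Q}}
\newcommand{\Uc}{\mathcal{U}}
\newcommand{\pf}{\mathfrak{p}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\wt}{wt}

\begin{document}

\title{Nonlinear affine group schemes over regular rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a smooth affine group scheme over $\Fp[x_1,x_2,x_3]$ which is not a closed subgroup of any $\GL_n$. The group is commutative, and each of its fibers is isomorphic to $\Ga^3$. This gives a negative answer to the question of whether flat affine group schemes of finite type over a regular ring are linear.

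As applications, we show that all such group schemes over a regular noetherian ring of characteristic $p$ are linear exactly when the ring has dimension at most two, and that equivariant resolution fails for a smooth group over a smooth affine threefold.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

An affine group scheme $G$ over a ring $R$ is \textbf{linear} when it is isomorphic to a closed subgroup scheme of $\GL(V)$ for some finitely generated projective $R$-module $V$. Over a field every affine group scheme of finite type is linear. One takes a finite dimensional space of functions on $G$ which is stable under translation and generates the coordinate ring.

If $G$ is flat and of finite type over a noetherian ring, the same procedure still yields a finitely generated module of functions \cite{Se}. But this module need not be projective, and over a singular base the difficulty can be fatal. For example, a torus over a nodal curve with infinite monodromy is not linear (see \cite{Gi}). It has long been asked whether regularity of the base removes the difficulty. For the problem and its history see \cite[Exp.~VI$_{\mathrm B}$, \S\S11, 13]{SGA3}, \cite[1.4.5]{BT}, \cite{Th} and \cite[\S2.3]{Co}, and for its relation with the resolution property of stacks see \cite{To}. The problem has two forms:
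\begin{enumerate}
\item Is every flat, or at least every smooth, affine group scheme of finite type over a regular ring linear?
\item Is every finitely generated representation of such a group a quotient of a representation on a finitely generated projective module?
\end{enumerate}

Both answers are positive in low dimension. The case of a Dedekind ring is in \cite{BT}. Thomason \cite{Th} treated smooth groups with connected fibers over a regular base of dimension two, as well as reductive groups over a normal base of any dimension. For arbitrary flat groups, the best result that we know is the following.

\begin{thm}\label{T:known}\textup{(\cite[Exp.~VI$_{\mathrm B}$, \S13]{SGA3})}
Over a regular noetherian ring of dimension at most two, every flat affine group scheme of finite type is linear.
\end{thm}

The proof rests on the fact that reflexive modules over such a ring are projective, and so it says nothing in dimension three. We show that the statement itself fails there, and that both questions have a negative answer. A regular sequence will always be assumed to generate a proper ideal.

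\begin{thm}\label{T:main}
Let $R$ be a ring of characteristic $p>0$, let $x_1,x_2,x_3$ be a regular sequence in $R$, and put $I=(x_1,x_2,x_3)$. There is a commutative group scheme $G$ over $R$, with underlying scheme $\Ab^3_R$, which has the following properties.
\begin{enumerate}
\item $G$ is isomorphic to $\Ga^3$ over each of the rings $R[1/x_i]$ and over $R/I$. In particular every fiber of $G$ is isomorphic to $\Ga^3$.
\item $G$ is linear over $R/I^n$ for every $n$.
\item Every homomorphism $G\to\GL(V)$, with $V$ a finitely generated projective $R$-module, is trivial over $R/I$.
\end{enumerate}
Thus $G$ is smooth and affine with connected fibers, and is not linear.
\end{thm}

For $R=\Fp[x_1,x_2,x_3]$ this is a counterexample over affine $3$-space, and by Theorem \ref{T:known} the dimension of the base cannot be lowered. Parts (1) and (2) show that the failure of linearity can be seen neither away from the origin nor on any infinitesimal neighborhood of it. Our construction uses the Frobenius map, and we do not settle the questions for bases of characteristic zero or of mixed characteristic.

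It may help to see the example first for $p=2$, where the formulas are shortest. Write $x=(x_1,x_2,x_3)$, let $q$ be a power of $2$, and twist the addition of vectors by a $2$-cocycle:
\begin{equation}\label{E:intro}
b*b':=b+b'+\det(x,b,b')^q\,x,\qquad b,b'\in\Ab^3_R.
\end{equation}
This is associative because the determinant does not change when a multiple of $x$ is added to $b$ or to $b'$. When $q=1$ the twist is bilinear. Translation then preserves the span of the functions $1,b_1,b_2,b_3$, and this span is a faithful representation.

Now suppose $q>1$. Translating $b_i$ produces the functions $b_j^q$, and translating those produces the $b_j^{q^2}$, and so on. The process can be stopped, because only combinations such as $(x_jb_k-x_kb_j)^q$ really occur, and these are additive functions on the group. But the three combinations satisfy a Koszul relation, and the module which they span is not projective. So the obvious construction forces a choice between finite rank and projectivity. We prove that for $q\geq 8$ every construction does.

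The proof attaches to a representation $\rho$ an integer $\eps$, the largest amount by which the degree in $b$ of a term of $\rho(b)$ exceeds the $I$-adic order of its coefficient. If $\eps>0$, an elementary fact about weights for $\mathrm{SL}_2$ shows that the one-parameter subgroup $\rho(\lambda x)$ has a term of high degree and small order. The cocycle magnifies that term by a factor which grows with $q$. On the other hand, the magnified term occurs in a product of only three values of $\rho$. For large $q$ these two facts are incompatible.

The sections are arranged as follows.

In Section \ref{S:group} we write down a symmetric cocycle for every prime $p$, define the group, and prove parts (1) and (2) of Theorem \ref{T:main}.

In Section \ref{S:excess} we introduce the filtration which compares degree with order and prove the lemma on weights. Section \ref{S:reps} uses these to prove part (3).

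In Section \ref{S:apps} we answer the two questions above, and we show that the classifying stack of $G$ is not a quotient stack on any representable \'etale neighborhood of the origin.

\section{The twisted vector group}\label{S:group}

Fix a prime $p$, and fix a power $q$ of $p$ with
\[ q>5. \]
We will construct the group over $R_0=\Fp[x_1,x_2,x_3]$, and then extend scalars. Since $R_0$ is a domain, polynomial identities over it may be checked after inverting the $x_i$.

\subsection{The cocycle}

Let $b=(b_1,b_2,b_3)$ and $b'=(b_1',b_2',b_3')$ be two sets of variables. For a polynomial $f(b)$ write
\[ \delta f(b,b'):=f(b+b')-f(b)-f(b'). \]
We call $f$ \textbf{additive} if $\delta f=0$, and \textbf{invariant} if $f(b+\lambda x)=f(b)$ for an indeterminate $\lambda$. The components
\[ y_1=x_2b_3-x_3b_2,\qquad y_2=x_3b_1-x_1b_3,\qquad y_3=x_1b_2-x_2b_1 \]
of the cross product of $x$ and $b$ are both additive and invariant, and they satisfy
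\begin{equation}\label{E:koszul}
x_1y_1+x_2y_2+x_3y_3=0.
\end{equation}
Put
\[ \psi:=y_1^{p-1}y_2/x_3,\qquad c_0:=\delta\psi,\qquad c:=c_0^{\,q}=\delta(\psi^q). \]
The function $\psi$ has a pole along $x_3=0$. The point of the definition is that its coboundary does not.

\begin{lem}\label{L:cocycle}
The function $c_0$ is a nonzero element of $\Fp[x,b,b']$. It is homogeneous of degree $p-1$ in $x$, and of degree $p$ in $(b,b')$. The polynomial $c$ satisfies:
\begin{enumerate}
\item[(i)] $c(b,b')+c(b+b',b'')=c(b',b'')+c(b,b'+b'')$;
\item[(ii)] $c(b,b')=c(b',b)$, and $c(b,0)=c(b,-b)=0$;
\item[(iii)] $c(b+\lambda x,b')=c(b,b')=c(b,b'+\lambda x)$.
\end{enumerate}
\end{lem}

\begin{proof}
Modulo $x_3$ we have $y_1^{p-1}y_2\equiv-x_1x_2^{p-1}b_3^p$, which is additive. Hence $\delta(y_1^{p-1}y_2)$ is divisible by $x_3$, and $c_0$ is a polynomial. The degrees are clear, since each $y_i$ is linear in $x$ and in $b$.

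Let $y_i'$ be the same expressions in $b'$. Then $y_1,y_2,y_1',y_2'$ are algebraically independent over $\Fp(x)$, and the monomial $y_1^{p-1}y_2'$ occurs in
\[ \delta(y_1^{p-1}y_2)=(y_1+y_1')^{p-1}(y_2+y_2')-y_1^{p-1}y_2-(y_1')^{p-1}y_2' \]
with coefficient $1$. So $c_0\neq0$.

Property (i) and the symmetry of $c$ hold for any coboundary. The rest of (ii) follows from $\psi(0)=0$ and $\psi(-b)=(-1)^p\psi(b)=-\psi(b)$. Property (iii) holds because $\psi$ is invariant.
\end{proof}

When $p=2$ one finds $c_0=\det(x,b,b')$, so that $c$ is the cocycle of \eqref{E:intro}.

\subsection{The group}

\begin{defn}\label{D:group}
Let $R$ be an $\Fp$-algebra and let $x=(x_1,x_2,x_3)$ be a triple of elements of $R$. The \textbf{twisted vector group} $G$ attached to $x$ is the scheme $\Ab^3_R$ with the operation
\[ b*b':=b+b'+c(b,b')\,x. \]
We write $A=R[b_1,b_2,b_3]$ for its coordinate ring.
\end{defn}

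\begin{prop}\label{P:group}
The operation $*$ makes $G$ a commutative group scheme, with identity $0$ and inverse $b\mapsto-b$. Moreover
\begin{align}
b*(\lambda x)&=b+\lambda x, \label{E:shift}\\
b*b'&=(b+b')*\bigl(c(b,b')\,x\bigr). \label{E:twist}
\end{align}
\end{prop}

\begin{proof}
By Lemma \ref{L:cocycle}(iii),
\[ (b*b')*b''=b+b'+b''+\bigl(c(b,b')+c(b+b',b'')\bigr)x, \]
and similarly
\[ b*(b'*b'')=b+b'+b''+\bigl(c(b',b'')+c(b,b'+b'')\bigr)x. \]
These agree by (i). Commutativity, the identity and the inverse come from (ii). Finally $c(b,\lambda x)=c(b,0)=0$, which gives \eqref{E:shift}, and \eqref{E:twist} is a special case of \eqref{E:shift}.
\end{proof}

\subsection{The group away from the origin}

\begin{prop}\label{P:away}
Over each $R[1/x_i]$, and over $R/(x_1,x_2,x_3)$, the group $G$ is isomorphic to $\Ga^3$.
\end{prop}

\begin{proof}
Modulo $(x_1,x_2,x_3)$ the operation is ordinary addition. For the other cases it suffices to treat $R=R_0$.

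We claim that for each $i$ there is an invariant $\psi_i\in R_0[1/x_i][b]$ with $\delta\psi_i=c_0$. Take $\psi_3=\psi$. Eliminating $y_2$ by means of \eqref{E:koszul} gives
\[ \psi=-\frac{x_1y_1^p}{x_2x_3}+\psi_2,\qquad \psi_2:=-\frac{y_1^{p-1}y_3}{x_2}. \]
Eliminating $y_1$ instead gives
\[ \psi=\frac{x_2^{p-1}y_2^p}{x_1^{p-1}x_3}+\psi_1,\qquad
\psi_1:=\frac{y_2}{x_1^{p-1}}\cdot\frac{(x_2y_2+x_3y_3)^{p-1}-(x_2y_2)^{p-1}}{x_3}, \]
where the last fraction is a polynomial. In both cases $\psi-\psi_i$ is additive, so the claim holds.

Now put $\Theta(b)=b-\psi_i(b)^q\,x$. Since $\psi_i$ is invariant, $\Theta$ is an automorphism of affine $3$-space over $R_0[1/x_i]$, with inverse $b\mapsto b+\psi_i(b)^q\,x$. Also
\[ \Theta(b*b')=b+b'+\bigl(c(b,b')-\psi_i(b+b')^q\bigr)x=\Theta(b)+\Theta(b'). \qedhere \]
\end{proof}

\subsection{The group near the origin}

We recall how representations are found inside the coordinate ring. Let $H$ be a flat affine group scheme with coordinate ring $B$, comultiplication $\Delta$ and counit $\eta$. Let $V$ be a $B$-comodule which is finitely generated and projective over the base, with coaction $\Delta_V:V\to V\otimes B$. The \textbf{matrix coefficients} of $V$ are the functions $(\ell\otimes1)\Delta_V(v)$, where $v\in V$ and $\ell$ is a linear form on $V$. They lie in the image of the coordinate ring of $\GL(V)$.

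\begin{lem}\label{L:coeff}
If $f:V\to B$ is a map of comodules, then every element of $f(V)$ is a matrix coefficient of $V$. In particular, if $f(V)$ generates $B$ as an algebra, then $H\to\GL(V)$ is a closed immersion.
\end{lem}

\begin{proof}
We have $f(v)=(\eta\otimes1)\Delta f(v)=\bigl((\eta\circ f)\otimes1\bigr)\Delta_V(v)$.
\end{proof}

\begin{prop}\label{P:near}
If $x_1,x_2,x_3$ are nilpotent in $R$, then $G$ is linear.
\end{prop}

\begin{proof}
Choose $m$ so that $x_i^{q^m}=0$ for all $i$. For $0\leq j\leq m$, give the function $u_{j,i}=b_i^{q^j}$ the weight $p^{m-j}$. Let $W_N\subset A$ be the span of the products of these functions which have total weight at most $N$. It is spanned by finitely many monomials in $b$, so it is free of finite rank.

The comultiplication is
\[ \Delta u_{j,i}=u_{j,i}\otimes1+1\otimes u_{j,i}+x_i^{q^j}\,c_0(b\otimes1,1\otimes b)^{q^{j+1}}. \]
For $j=m$ the last term vanishes. For $j<m$ it is a polynomial of degree $p$ in the elements $u_{j+1,k}\otimes1$ and $1\otimes u_{j+1,k}$. In either case $\Delta u_{j,i}\in W_{p^{m-j}}\otimes A$.

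Since $\Delta$ is multiplicative, each $W_N$ is a subcomodule. The subcomodule $W_{p^m}$ contains $b_1,b_2,b_3$, so Lemma \ref{L:coeff} applies.
\end{proof}

Propositions \ref{P:away} and \ref{P:near} prove parts (1) and (2) of Theorem \ref{T:main}. Notice that the rank of the representation just constructed grows with the order of nilpotence.

\section{The excess filtration}\label{S:excess}

In this section and the next, $R$ is an $\Fp$-algebra, $x_1,x_2,x_3$ is a regular sequence in $R$, and $I=(x_1,x_2,x_3)$. We fix a finitely generated projective $R$-module $V$ and put
\[ E=\End_R(V),\qquad \overline E=E/IE. \]
By convention $I^n=R$ for $n\leq0$.

\subsection{Definitions}

Since the sequence is regular, $\bigoplus I^n/I^{n+1}$ is the polynomial ring over $R/I$ on the classes $X_i$ of the $x_i$ \cite[Theorem 16.2]{Ma}. Since $E$ is a projective module, it follows that
\begin{equation}\label{E:gr}
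\bigoplus_{n\geq0}I^nE/I^{n+1}E\simeq\overline E[X_1,X_2,X_3].
\end{equation}
This is the only way in which the hypotheses on $x$ and $V$ will be used.

Consider the ring $E[b,b',\lambda]$ of polynomials in seven central variables. Give each $b_i$ and $b_i'$ the weight $1$, and give $\lambda$ the weight $2$. Write $\wt\mu$ for the weight of a monomial $\mu$ in these variables.

\begin{defn}
The \textbf{excess filtration} of $E[b,b',\lambda]$ is the increasing filtration
\[ F_m:=\bigoplus_\mu I^{\wt\mu-m}E\cdot\mu,\qquad m\in\mathbb{Z}. \]
The \textbf{excess} of a monomial $X^\beta\mu$ is $\wt\mu-|\beta|$.
\end{defn}

Every polynomial lies in some $F_m$. By \eqref{E:gr}, the quotient $F_m/F_{m-1}$ is the part of $\overline E[X,b,b',\lambda]$ spanned by the monomials of excess $m$. We call the class $\sigma_m(P)$ of an element $P\in F_m$ its \textbf{symbol}.

\begin{lem}\label{L:filtration}
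The excess filtration has the following properties.
\begin{enumerate}
\item $F_mF_{m'}\subset F_{m+m'}$. If $P\in F_m$, then each term of $P$ lies in $F_m$.
\item Suppose that $P(b)\in F_m$ involves only the variables $b$, and that its symbol is $\overline P(X,b)$. Then $P(b')$, $P(-b-b')$ and $P(b+\lambda x)$ lie in $F_m$, and
\[ \sigma_m\bigl(P(b+\lambda x)\bigr)=\overline P(X,b+\lambda X). \]
\item Let $T\in I^nE\smallsetminus I^{n+1}E$. Let $g\in\Fp[X,b,b']$ be nonzero, homogeneous of degree $s$ in $X$ and of degree $t$ in $(b,b')$. Then $T\,g(x,b,b')$ lies in $F_{t-s-n}$ but not in $F_{t-s-n-1}$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (1) is immediate, and so are the assertions about $P(b')$ and $P(-b-b')$. For the last assertion of (2), it is enough to consider a single term $Tb^\alpha$. Its image under the substitution is a sum of integer multiples of the terms
\[ Tx^\gamma\cdot\lambda^{|\gamma|}b^{\alpha-\gamma}. \]
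Here the weight has gone up by $|\gamma|$, and the coefficient has been multiplied by $x^\gamma\in I^{|\gamma|}$. So the substitution preserves each $F_m$, and on symbols it replaces $b$ by $b+\lambda X$.

For (3), let $\overline T\in\overline E[X]$ be the class of $T$ in $I^nE/I^{n+1}E$. The element $T\,g(x,b,b')$ lies in $F_{t-s-n}$ and has symbol $\overline Tg$. The module
\[ \overline E[X,b,b']=\overline E\otimes_{\Fp}\Fp[X,b,b'] \]
is free over the domain $\Fp[X,b,b']$, so $\overline Tg\neq0$.
\end{proof}

\subsection{A lemma on weights}

The group $\mathrm{SL}_2$ acts on polynomials in the pairs of variables $(X_i,b_i)$, and excess is the weight for its diagonal torus. The next lemma is the familiar fact that a root subgroup carries a weight vector at least as far as the opposite weight. We give a direct proof which is valid in any characteristic.

\begin{lem}\label{L:weights}
Let $M$ be an abelian group, and let $P\in M[X,b]$ be a nonzero polynomial all of whose monomials have excess $\eps$. Then $P(X,b+\lambda X)$ has degree at least $\eps$ in $\lambda$.
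\end{lem}

\begin{proof}
Let $d$ be that degree. The hypothesis on $P$ says that
\[ P(\lambda^{-1}X,\lambda b)=\lambda^\eps P(X,b). \]
Introduce new variables $Y=(Y_1,Y_2,Y_3)$, and substitute $X=Y-\lambda^{-1}b$ into $P(X,b+\lambda X)$. No positive power of $\lambda$ is introduced, so the result is a Laurent polynomial in $\lambda$ whose exponents are all at most $d$. On the other hand the result is
\[ P(Y-\lambda^{-1}b,\lambda Y)=\lambda^\eps P(\lambda Y-b,Y). \]
The coefficient of $\lambda^\eps$ on the right is $P(-b,Y)$, which is not zero. Hence $\eps\leq d$.
\end{proof}

\section{Representations of the twisted vector group}\label{S:reps}

A homomorphism $G\to\GL(V)$ is the same thing as a polynomial
\[ \rho(b)=\sum_\alpha\rho_\alpha b^\alpha\in E[b] \]
with $\rho(0)=1$ and $\rho(b*b')=\rho(b)\rho(b')$. We prove a slightly stronger statement than part (3) of Theorem \ref{T:main}.

\begin{thm}\label{T:reps}
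For every homomorphism $\rho:G\to\GL(V)$ and every multi-index $\alpha$, we have $\rho_\alpha\in I^{|\alpha|}E$.
\end{thm}

\begin{proof}
The assertion is that $\rho(b)\in F_0$. Suppose not, and let $\eps\geq1$ be the least integer such that $\rho(b)\in F_\eps$. Then the symbol $P=\sigma_\eps(\rho(b))\in\overline E[X,b]$ is nonzero. Put
\[ z(\lambda):=\rho(\lambda x)=\sum_j z_j\lambda^j,\qquad z_j\in E. \]
By Proposition \ref{P:group} we have the two identities
\begin{align}
\rho(b+\lambda x)&=\rho(b)\,z(\lambda), \label{E:first}\\
z\bigl(c(b,b')\bigr)&=\rho(-b-b')\,\rho(b)\,\rho(b'). \label{E:second}
\end{align}
The first will show that one coefficient of $z$ has small order, and the second that the same coefficient has large order.

\medskip
\noindent\underline{The upper bound.}
By Lemma \ref{L:filtration}(2), the left side of \eqref{E:first} lies in $F_\eps$ and has symbol $P(X,b+\lambda X)$. Let $d$ be the degree of this symbol in $\lambda$. Lemma \ref{L:weights} gives
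\begin{equation}\label{E:degree}
d\geq\eps\geq1.
\end{equation}
The part of \eqref{E:first} of degree $d$ in $\lambda$ is $\rho(b)z_d\lambda^d$. By the choice of $d$ it does not lie in $F_{\eps-1}$. Since $\rho(b)\in F_\eps$, it follows that $z_d\lambda^d\notin F_{-1}$, which means that $z_d\notin I^{2d+1}E$. So there is an integer $n\geq0$ with
\begin{equation}\label{E:upper}
z_d\in I^nE\smallsetminus I^{n+1}E,\qquad n\leq2d.
\end{equation}

\medskip
\noindent\underline{The lower bound.}
By parts (1) and (2) of Lemma \ref{L:filtration}, the right side of \eqref{E:second} lies in $F_{3\eps}$. The left side is $\sum_jz_jc_0^{\,qj}$, and its $j$th summand is homogeneous of degree $pqj$ in $(b,b')$. These degrees are distinct, so each summand lies in $F_{3\eps}$. In particular
\[ z_d\,c_0^{\,qd}\in F_{3\eps}. \]
By Lemma \ref{L:cocycle}, $c_0^{\,qd}$ is a nonzero polynomial over $\Fp$, of degree $(p-1)qd$ in $x$ and of degree $pqd$ in $(b,b')$. By Lemma \ref{L:filtration}(3), therefore, $z_dc_0^{\,qd}\notin F_{qd-n-1}$. We conclude that
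\begin{equation}\label{E:lower}
qd-n\leq3\eps.
\end{equation}

\medskip
Combining \eqref{E:degree}, \eqref{E:upper} and \eqref{E:lower} gives
\[ qd\leq n+3\eps\leq5d. \]
Since $d\geq1$ and $q>5$, this is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:main}]
Let $G$ be the twisted vector group attached to $x$. Parts (1) and (2) were proved in Section \ref{S:group}. By Theorem \ref{T:reps}, every representation satisfies $\rho(b)\equiv1$ modulo $I$, which is part (3). Over the nonzero ring $R/I$ the group $G$ is $\Ga^3$, so no such $\rho$ is a closed immersion.
\end{proof}

\begin{rem}\label{R:basechange}
The formation of $G$ commutes with base change. Hence part (3) continues to hold over every $R$-algebra in which $x_1,x_2,x_3$ is still a regular sequence, for example over every flat $R$-algebra $R'$ with $IR'\neq R'$. So $G$ does not become linear after a faithfully flat extension. Over $\Fp[x_1,x_2,x_3]$, it stays nonlinear after localization, henselization or completion at the origin.
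\end{rem}

\section{Linearity and resolution over regular rings}\label{S:apps}

We now return to the questions of the introduction.

\subsection{Linearity}

\begin{thm}\label{T:dichotomy}
For a regular noetherian $\Fp$-algebra $R$, the following are equivalent.
\begin{enumerate}
\item Every flat affine group scheme of finite type over $R$ is linear.
\item Every smooth commutative affine group scheme over $R$ with connected fibers is linear.
\item $\dim R\leq2$.
\end{enumerate}
\end{thm}

\begin{proof}
Clearly (1) implies (2), and (3) implies (1) by Theorem \ref{T:known}. Suppose that $\dim R\geq3$. Choose a prime $\pf$ of height three, and elements $x_1,x_2,x_3\in R$ which form a regular system of parameters of $R_\pf$. The twisted vector group attached to $x$ is smooth, commutative and affine over $R$, with connected fibers. By Theorem \ref{T:main} it is not linear over $R_\pf$, so it is not linear over $R$.
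\end{proof}

\subsection{Equivariant resolution}

A flat affine group scheme over a noetherian ring has the \textbf{resolution property} if each of its representations on a finitely generated module is a quotient of a representation on a finitely generated projective module. This is the property studied in \cite{Th}.

\begin{thm}\label{T:resolution}
In the situation of Theorem \ref{T:main}, suppose that $R$ is noetherian. Then $G$ does not have the resolution property. Moreover the regular representation $A$, which is a free $R$-module, is not a quotient of any direct sum of representations on finitely generated projective modules.
\end{thm}

\begin{proof}
Let $V$ be a representation on a finitely generated projective module, and let $f:V\to A$ be a map of comodules. By Lemma \ref{L:coeff}, $f(V)$ consists of matrix coefficients of $V$. By Theorem \ref{T:reps}, these lie in the submodule $R+IA$. This submodule does not contain $b_1$, which proves the second assertion.

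Since $R$ is noetherian and $A$ is flat, $b_1$ lies in a subcomodule $M\subset A$ which is finitely generated over $R$ \cite[\S1.5]{Se}. By the previous paragraph, no map of comodules $V\to M$ is surjective.
\end{proof}

\subsection{The classifying stack}

An algebraic stack is a \textbf{quotient stack} if it has the form $[Z/\GL_n]$ with $Z$ an algebraic space. Such a stack carries a vector bundle on whose fibers the stabilizer groups act faithfully \cite{EHKV}. Alper, Hall and Rydh \cite{AHR} proved that a quasi-separated stack, locally of finite type over an algebraically closed field and with affine stabilizers, is \'etale locally a quotient stack near each closed point with linearly reductive stabilizer. The stack in the next theorem shows what can happen at a point with unipotent stabilizer, even in the presence of smoothness.

\begin{thm}\label{T:stack}
Let $k$ be a field of characteristic $p$, let $R=k[x_1,x_2,x_3]$, and let $G$ be the twisted vector group attached to $x$. The classifying stack $BG$ is smooth and of finite type over $k$, and it has affine diagonal. If $\Uc\to BG$ is a representable \'etale morphism whose image contains the point over the origin, then $\Uc$ is not a quotient stack.
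\end{thm}

\begin{proof}
The first assertion holds because $G$ is smooth and affine over $R$.

Write $\Uc=[W/G]$, where $W$ is an algebraic space with a $G$-action which is \'etale over $\Spec R$. We claim that the action is trivial. The diagonal of $W$ over $R$ is an open immersion, so the equalizer of the action and the projection is an open subspace of $G\times_RW$. This subspace contains every point, because each geometric fiber of $G$ is connected and acts on an \'etale space over a field. So it is all of $G\times_RW$, as claimed.

Hence $\Uc$ is the classifying stack of $G\times_RW$ over $W$. Let $R'$ be the strict henselization of $W$ at a point over the origin. A vector bundle on $\Uc$ gives a representation of $G$ over $R'$ on a free module of finite rank. The ring $R'$ is flat over $R$ and $IR'\neq R'$. By Remark \ref{R:basechange}, the representation is trivial on the closed fiber. So the stabilizer $\Ga^3$ at this point acts trivially on the fiber of every vector bundle on $\Uc$.
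\end{proof}

\subsection{A remark on the characteristic}

The characteristic entered the construction twice. The additivity of $b_3^p$ removed the pole of $\delta\psi$, and the additivity of the $q$th power map turned the cocycle $c_0$, of excess $1$, into a cocycle of excess $q$. The first use is a convenience, which makes the group commutative. Indeed, $\det(x,b,b')$ is a cocycle of excess $1$ with property (iii) of Lemma \ref{L:cocycle} over any ring. The second use is essential, since the proof of Theorem \ref{T:reps} needs a cocycle of excess greater than five. We do not know whether a flat affine group scheme of finite type over $\Qb[x_1,x_2,x_3]$, or over a regular domain of mixed characteristic, can fail to be linear.

\end{document}
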